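\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\reptitle}{}
\newtheorem*{repinner}{\reptitle}
\newenvironment{restated}[1]{\renewcommand{\reptitle}{#1}\begin{repinner}}{\end{repinner}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newenvironment{pnum}{\begin{enumerate}[label=(\roman*),itemsep=0pt]}{\end{enumerate}}
\renewcommand\thepart{\Alph{part}}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\fE}{\mathsf{f}E}
\newcommand{\Env}{\mathsf{U}}
\newcommand{\cT}{\mathcal{T}}
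\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\hq}{/\!\!/}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Met}{Met}
\DeclareMathOperator{\arcosh}{arcosh}

\begin{document}

\begin{center}
\textbf{\large The Homotopy Type of the Moduli Space of Schottky Groups\\ of Dimension Less Than One}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
Schottky groups acting on the $n$-sphere can be assembled from configurations of round disks. We prove that, for groups with a small limit set, this assembly accounts for the entire topology of the moduli space. For all $n\ge 1$, $g\ge 2$ and $0<t\le 1$, the moduli space of convex cocompact free groups of rank $g$ whose limit set has Hausdorff dimension less than $t$ is weakly equivalent to the genus $g$ part of the derived modular envelope of the framed little $n$-disks operad. This gives the modular envelope a geometric meaning in every dimension, extending the descriptions of Costello for $n=1$ and Giansiracusa for $n=2$. As the main application, we determine the homotopy type of the moduli space of locally conformally flat metrics of positive scalar curvature on the connected sum of $g$ copies of $S^1\times S^3$. For $n=2$, we find that the inclusion of the groups of dimension less than $t$ into Schottky space is a homotopy equivalence.
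\end{abstract}

\tableofcontents

\section{Introduction and summary}
One of the oldest sources of Kleinian groups is a collection of $2g$ disjoint round disks in the sphere $S^n$. Möbius transformations that pair the disks, each sending the outside of one disk to the inside of its partner, generate a free group of rank $g$, a \emph{classical Schottky group}. The construction has a more flexible form: Take a finite connected graph of rank $g$, place at each vertex a copy of $S^n$ with one framed round disk per adjacent half edge, and glue the complements of the disks as the edges prescribe. A sphere with framed disks is an operation of the \emph{framed little $n$-disks operad} $\fE_n$, which Budney~\cite{budney} showed to be cyclic in the sense of~\cite{gk}. All such gluings, together with homotopies for the contractions of edges, form a space $\Env_g(\fE_n)$. It is the genus $g$ part of Costello's \emph{derived modular envelope}~\cite{costello}.

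In low dimensions, this space is familiar. For $n=1$, it is the ribbon graph model for the moduli space of surfaces with boundary~\cite{costello}. For $n=2$, Giansiracusa~\cite{giansiracusa} identified it with the classifying space of the handlebody group. For $n=3$, a related use of sphere systems describes classifying spaces of diffeomorphism groups of three-manifolds~\cite{bbs}. These descriptions depend on the contractibility of diffeomorphism groups of disks, which fails in high dimensions.

A seemingly different space is obtained by imposing an inequality. The limit set of a convex cocompact group has a Hausdorff dimension $\delta$. We denote by $\cS_g^n(t)$ the moduli space of orientation-preserving convex cocompact free groups of rank $g$ on $S^n$ with $\delta<t$. It is understood as a stack, so isometries are kept as automorphisms. The value $t=1$ is of particular interest. For $n=2$, it bounds the domain of absolute convergence of series such as the Basmajian series in~\cite{he}. For $n=4$, it marks the transition from positive to negative scalar curvature on the conformal boundary~\cite{sy,nayatani}.

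Much is known about the \emph{individual} groups in this range. Kapovich~\cite[Problem~1.6]{kapovich} asked whether finitely generated groups with critical exponent less than one are geometrically finite and of classical Schottky type. For geometric finiteness, see Liu and Wang~\cite{lw}. Hou proved that groups of sufficiently small dimension are classical~\cite{hou13}, most recently with the bound $1/2$ for all $n$~\cite{hou26}; see also~\cite{hou16} for $n=2$. The topology of spaces of marked Schottky groups in higher dimensions, in particular their fundamental group, is studied by Seo~\cite{seo}. To our knowledge, the homotopy type of $\cS_g^n(t)$ has not been determined in the literature for $g\ge2$, $n\ge 2$ and $t\le 1$. The existence of disks for each group does not settle this problem, because the disks are far from unique and must be chosen coherently in families. Our main result is the following:

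\begin{restated}{Theorem~\ref{thmmain}}
For $n\ge 1$, $g\ge 2$ and $0<t\le 1$, there is a canonical zigzag of weak equivalences
\[ \cS_g^n(t)\ \simeq\ \Env_g(\fE_n)\ . \]
\end{restated}

We deduce this from a local-to-global theorem for spaces of representations that holds more generally for virtually free groups (Theorem~\ref{thmglobal}). Its proof has two parts:
\begin{itemize}
\item If $\delta<1$, almost every round hypersphere misses the limit set. Pushing the two sides of such a sphere apart lengthens every closed geodesic that crosses the corresponding hyperplane. For surfaces and disjoint arcs, this is Thurston's strip deformation~\cite{thurston}, developed in~\cite{pt,dgk}. Infinitesimally, the spheres need not be disjoint, so we can integrate over all those that keep a definite distance from the limit set. This gives a flow along which all closed geodesics grow exponentially. The required uniform estimate comes from a compactness argument with short carrier graphs in the manner of White and Souto~\cite{white,souto}.
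\item Once all closed geodesics are long, the convex core has a canonical system of thin necks. Conversely, every system of disks can be stretched until it consists of such necks. Comparing the two yields the theorem.
\end{itemize}

\subsection*{Conformally flat four-manifolds of positive scalar curvature}
For a closed manifold $M$, let $\Met(M)$ be the space of locally conformally flat metrics of positive scalar curvature. Bamler and Kleiner~\cite[Question~1.8]{bk} asked for its homotopy type in dimension three, and pointed out how little is known about the corresponding Teichmüller spaces; see also Deng~\cite{deng}. In dimension four, the manifolds carrying such metrics are classified~\cite{ctz}. However, $\Met(M)$ then inherits the largely unknown topology of the diffeomorphism group: already $\Met(S^4)\simeq\Diff(S^4)/\mathrm{O}(5)$ is not contractible~\cite{watanabe}. The natural four-dimensional problem therefore concerns the moduli space, and we solve it for free fundamental groups:

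\begin{restated}{Theorem~\ref{thmpsc}}
Let $M$ be the connected sum of $g\ge 2$ copies of $S^1\times S^3$. Then the homotopy quotient $\Met(M)\hq\Diff^+(M)$ is weakly equivalent to $\Env_g(\fE_4)$. It is connected, its fundamental group is an extension of $\Out(F_g)$ by $(\mathbb{Z}/2)^g$, its second homotopy group is $\mathbb{Z}/2$, and its third homotopy group has infinite rank.
\end{restated}

In dimension $n\ge5$, positive scalar curvature allows $\delta$ to exceed one. We make no claim about that range.

\subsection*{Comparison with larger spaces of representations}
The theorem also locates the groups of small dimension among all representations. For $n\ge2$, the space of convex cocompact representations with $\delta<t$ includes into the space of \emph{all} representations of $F_g$ by an $(n-1)$-connected map (Corollary~\ref{corconn}). This is sharp for even $n\ge4$ (Proposition~\ref{propinfinite}). On the Riemann sphere, we obtain:

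\begin{restated}{Corollary~\ref{corschottky}}
Let $n=2$, $g\ge2$ and $0<t\le1$. The inclusion of the Schottky representations with $\delta<t$ into the space of all Schottky representations of $F_g$ is a homotopy equivalence.
\end{restated}

\medskip\noindent\textsc{Structure of the article.} There are two parts:
\begin{enumerate}
\item[(A)] The proof of the local-to-global theorem. This part is hyperbolic geometry and uses no operads.
\item[(B)] The identification with the modular envelope, followed by the applications. From part~A, only the statements of Sections~\ref{secdisks} and~\ref{secglobal} are needed.
\end{enumerate}

\part{The geometric framework}

\section{Reminder on convex cocompact groups}\label{secreminder}
Fix $n\ge1$. We realize $\HH=\HH^{n+1}$ as the future sheet of $\langle o,o\rangle=-1$ in $\mathbb{R}^{n+1,1}$, and $S^n$ as the space of future null rays. In part~A, the group $G$ may be the isometry group of $\HH$ or its orientation-preserving subgroup. Its Lie algebra is $\mathfrak{g}$.

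Given $o\in\HH$, every point of $S^n$ is spanned by $o+a$ for a unique unit vector $a\in o^\perp$. We say that the point is $a$ when \emph{seen from $o$}. The cross ratio $|a-b|\,|c-d|\,/\,(|a-c|\,|b-d|)$ of four points does not depend on $o$. A unit tangent vector $\nu=(o,v)$ of $\HH$ has an opposite $-\nu=(o,-v)$. It determines a hyperplane $\Pi_\nu=\HH\cap v^\perp$, a closed round disk $D_\nu=\{x\in S^n:\langle v,x\rangle\ge0\}$, and an infinitesimal translation $A_\nu\in\mathfrak{g}$ given by $A_\nu z=\langle v,z\rangle o-\langle o,z\rangle v$. We have $A_{-\nu}=-A_\nu$ and, seen from $o$,
\begin{equation}\label{eqndisk}
\exp(sA_\nu)D_\nu=\{a: v\cdot a\ge\tanh s\}\ .
\end{equation}

Let $\Gamma$ be a group with a normal subgroup $F$ of finite index that is free of rank $g\ge2$. Fix a basis of $F$, and let $\|\gamma\|$ be the cyclically reduced word length of $\gamma\in F$. We denote by $R$ the space of faithful representations $\rho:\Gamma\to G$ that are \emph{convex cocompact}, meaning that the orbit maps are quasi-isometric embeddings. It is open in $\Hom(\Gamma,G)$. Since $H^2(\Gamma;\mathfrak{g})=0$, it is a smooth manifold whose tangent vectors are the cocycles $u(\gamma)=\dot\rho(\gamma)\rho(\gamma)^{-1}$, see~\cite{weil}.

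Each $\rho\in R$ has an equivariant boundary embedding $\xi_\rho:\partial F\to S^n$, which is jointly continuous in $\rho$ and the boundary point. Its image is the limit set $\Lambda_\rho$, and $\Gamma$ acts properly on $\HH\cup(S^n\setminus\Lambda_\rho)$. For $\gamma\in F\setminus\{1\}$, let $\ell_\gamma(\rho)$ be the translation length of $\rho(\gamma)$. We set
\[ \delta(\rho)=\dim_{\mathrm H}\Lambda_\rho\ ,\qquad \sys(\rho)=\min_{\gamma}\ell_\gamma(\rho)\ ,\qquad \mu(\rho)=\inf_\gamma\frac{\ell_\gamma(\rho)}{\|\gamma\|}\ ,\qquad R^{<t}=\{\rho\in R:\delta(\rho)<t\}\ . \]
We will use the Morse lemma and the local-to-global principle for quasi-geodesics~\cite[Chapter~3]{cdp}, as well as three standard facts:
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} The number $\delta(\rho)$ is the exponential growth rate in $r$ of the number of conjugacy classes of $F$ with $\ell_\gamma(\rho)\le r$, see~\cite{sullivan,ck}. In particular, increasing all lengths does not increase $\delta$.
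\item\label{R2} A faithful representation is convex cocompact if and only if $\mu(\rho)>0$. For the less obvious direction, note that any reduced word becomes cyclically reduced after appending a suitable letter.
\item\label{R3} Consider a sequence of isometric actions of a finitely generated group on $\HH$, or on a tree, in which each element has bounded translation length. Then there are points that the generators move by a bounded amount. Otherwise, rescaling would produce an action on an $\mathbb{R}$-tree with neither a fixed point nor a hyperbolic element~\cite{bestvina,paulin}.
\end{enumerate}
By~\ref{R2} and~\ref{R3}, for $\rho_0\in R$ and $C\ge1$ the set
\begin{equation}\label{eqncompact}
\{\rho\in R:\ \ell_\gamma(\rho_0)\le\ell_\gamma(\rho)\le C\ell_\gamma(\rho_0)\text{ for all }\gamma\}
\end{equation}
is compact modulo conjugation. Limits remain faithful because elements of a fixed finite order greater than one cannot converge to the identity.

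\begin{lemma}\label{lemvar}
\begin{pnum}
\item\label{vari} If the null vectors $x$ and $y$ span the attracting and the repelling fixed point of $\rho(\gamma)$, then $d\ell_\gamma(u)=\langle u(\gamma)x,y\rangle/\langle x,y\rangle$.
\item\label{varii} Let $\nu=(o,v)$ and $\varepsilon>0$. Suppose that $x$ and $y$, seen from $o$, are unit vectors $a$ and $b$ with $v\cdot a\ge\varepsilon$ and $v\cdot b\le-\varepsilon$. Then $\varepsilon\le\langle A_\nu x,y\rangle/\langle x,y\rangle\le1/\varepsilon$, and the geodesic from $y$ to $x$ passes within distance $\arcosh(1/\varepsilon)$ of $o$.
\item\label{variii} The functions $\ell_\gamma/\|\gamma\|$ on $R$ and $d\ell_\gamma/\|\gamma\|$ on $TR$ form equicontinuous families. In particular, $\mu$, $\sys$ and $\delta$ are continuous.
\end{pnum}
\end{lemma}

\begin{proof}
For~\ref{vari}, differentiate $\rho(\gamma)x=e^{\ell_\gamma}x$ and pair the result with $y$.

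In~\ref{varii}, the quotient equals $v\cdot(a-b)/(1-a\cdot b)=2\,v\cdot(a-b)/|a-b|^2$, and the distance equals $\arcosh(2/|a-b|)$. Both claims follow from $2\varepsilon\le v\cdot(a-b)\le|a-b|\le2$.

For~\ref{variii}, let $\gamma=s_1\cdots s_k$ be cyclically reduced. Let $x_j$ and $y_j$ span the fixed points of $\rho(s_j\cdots s_ks_1\cdots s_{j-1})$. By the chain rule, $\ell_\gamma$ is the sum of the logarithms of the expansion factors of $\rho(s_j)^{-1}$ at $x_j$. By the cocycle identity, $d\ell_\gamma(u)=\sum_j\langle u(s_j)x_j,y_j\rangle/\langle x_j,y_j\rangle$. In each sum, the summands are values of one continuous function on the product of $TR$ with the compact space of bi-infinite reduced words. This gives the equicontinuity. It follows that $\ell_\gamma(\rho)/\ell_\gamma(\rho_0)\to1$ uniformly in $\gamma$ as $\rho\to\rho_0$, and with~\ref{R1} we obtain the last statement.
\end{proof}

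\section{Degenerating sequences}\label{secdeg}
In this section, $(\rho_i)$ is a sequence in $R$ that satisfies one of the following hypotheses:
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item\label{hypa} There are $\mu_0,t_0>0$ with $\mu(\rho_i)\ge\mu_0$ and $\delta(\rho_i)\le t_0$ for all $i$.
\item\label{hypb} We have $\sys(\rho_i)\to\infty$.
\end{enumerate}
We pass to subsequences without changing the notation.

A \emph{carrier graph} for $\rho$ is a tree with a free cocompact action of $F$, together with a $\rho$-equivariant map to $\HH$ that sends edges to possibly constant geodesic segments. Its \emph{length} is the sum of the lengths of these segments over the orbits of edges. Deleting univalent vertices and straightening at bivalent ones does not increase the length. We can therefore choose for each $\rho_i$ a carrier graph with valences at least three whose length is within $1$ of the infimum.

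After passing to a subsequence, the quotient graphs are all the same graph $X$. With $\pi=\pi_1(X)$, we then have isomorphisms $\phi_i:\pi\to F$ and $\rho_i\phi_i$-equivariant maps $f_i:\widetilde X\to\HH$. We may also assume that each edge is either \emph{short}, meaning that its length stays bounded, or \emph{long}, meaning that its length tends to infinity. Let $d_i$ be the path metric on $\widetilde X$ in which short edges have length $1$ and long edges have the length of their image under $f_i$.

A \emph{piece} is a component $Z$ of the union of all vertices and short edges of $\widetilde X$. Its stabilizer $H\subset\pi$ acts cocompactly on it. Choose any $\alpha_i\in G$ such that $\alpha_if_i$ is bounded at one vertex of $Z$. Along a subsequence, the maps $\alpha_if_i|_Z$ converge to a map $f_\infty$, and the conjugates $\alpha_i(\rho_i\phi_i|_H)\alpha_i^{-1}$ converge to a representation $\sigma$ of $H$. Moreover, for each long half edge $h$ issuing from $Z$, the image of its edge converges to a geodesic ray, whose endpoint we call $z_h$. There are finitely many orbits of pieces, so one subsequence serves for all of them.

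\begin{lemma}\label{lemdeg}
After passing to a subsequence, the following holds:
\begin{pnum}
\item\label{degi} Under~\ref{hypb}, the group $H$ is trivial. Under~\ref{hypa}, the representation $\sigma$ is convex cocompact, and its limit set $\Lambda_\sigma$ has dimension at most $t_0$.
\item\label{degii} The points $z_h$ belonging to a piece are pairwise distinct and do not lie in $\Lambda_\sigma$.
\item\label{degiii} The maps $f_i:(\widetilde X,d_i)\to\HH$ are quasi-isometric embeddings with constants independent of $i$.
\end{pnum}
\end{lemma}

\begin{proof}
We fix a piece and suppress $\alpha_i$ in the notation.

\ref{degi} Each $\eta\in H$ has bounded translation length along the sequence. This settles case~\ref{hypb}. In case~\ref{hypa}, it implies that $\|\phi_i(\eta)\|$ is bounded. Applying~\ref{R3} to the Cayley tree of $F$, we may assume that all $\phi_i|_H$ are conjugate to one injection $\phi:H\to F$. The translation length of $\sigma(\eta)$ is then at least $\mu_0\|\phi(\eta)\|$. Finitely generated subgroups of $F$ are undistorted, so $\sigma$ is convex cocompact by~\ref{R2}, or directly if $H$ is cyclic. If $H$ has rank at most one, $\Lambda_\sigma$ is finite. Otherwise, $\delta(\sigma)=\lim\delta(\rho_i\phi_i|_H)\le t_0$ by Lemma~\ref{lemvar}~\ref{variii}.

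In particular, $f_\infty$ is a quasi-isometric embedding. By cocompactness and the local-to-global principle, so are the $f_i|_Z$ for large $i$, with uniform constants. By the Morse lemma, this implies:
\begin{equation}\label{eqnaccum}
\text{If $y_i\to\infty$ in $Z$, then all accumulation points of $f_i(y_i)$ lie in $\Lambda_\sigma$.}
\end{equation}

\ref{degii} Suppose $z_h\in\Lambda_\sigma$. Then the ray to $z_h$ stays within some distance $D$ of the images of the vertices of $Z$. Choose a vertex $y\in Z$ such that $f_\infty(y)$ is within $D$ of the point at distance $D+3$ along the ray. Detach $h$ from its vertex and attach it to $y$, equivariantly. The result is again a tree, because collapsing the pieces gives the same tree as before. After straightening the moved edges, we have a carrier graph that is shorter by at least $3-o(1)$. This contradicts the choice of $f_i$.

Suppose next that $z_h=z_{h'}$ with $h\ne h'$. Non-trivial elements of $H$ fix only points of $\Lambda_\sigma$, so $h$ and $h'$ lie in different orbits. The two rays are asymptotic. Hence there are points $p$ on the first and $p'$ on the second with $d(p,p')\le1$, such that $p'$ has distance at least $4$ from the start of its ray. Subdivide the edge of $h$ at a point whose image converges to $p$, and attach $h'$ to the new vertex, equivariantly. As before, this gives a carrier graph that is shorter by at least $3-o(1)$, a contradiction.

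\ref{degiii} The $f_i$ are uniformly Lipschitz, and the long edges become arbitrarily long. By the local-to-global principle, it suffices to prove a uniform lower bound for paths that contain no entire long edge. Unless it lies inside one edge, such a path consists of a path in a piece $Z$ and at most two initial segments of long edges at its ends.

Let $y_h\in Z$ be the vertex of $h$. The Gromov products $(f_i(q)\,|\,f_i(y))_{f_i(y_h)}$, for $q$ on the edge of $h$ and $y\in Z$, are bounded uniformly for large $i$. If they were not, we could fix $h$ by cocompactness and find $y_i\to\infty$ with $f_i(y_i)\to z_h$. This contradicts~\eqref{eqnaccum} and~\ref{degii}. The bound takes care of paths with one such initial segment.

Now let $q$ and $q'$ lie on the edges of $h\ne h'$. The broken geodesic through the images of $q,y_h,y_{h'},q'$ has bounded Gromov products at both corners. If its middle segment is longer than a suitable constant, its length therefore exceeds the distance between its endpoints by a bounded amount only. The remaining pairs $(h,h')$ fall into finitely many $H$-orbits, and for them the same conclusion follows from $z_h\ne z_{h'}$. Together with the uniform estimate for $f_i|_Z$, this proves the claim.
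\end{proof}

\begin{proposition}\label{proplimit}
Assume~\ref{hypa}. If the sets $\Lambda_{\rho_i}$ converge in the Hausdorff topology to a set $\Lambda_\infty$, then $\dim_{\mathrm H}\Lambda_\infty\le t_0$.
\end{proposition}

\begin{proof}
We may assume that $\Lambda_\infty$ has at least two points. Then geodesics with endpoints in $\Lambda_{\rho_i}$ meet a fixed compact set. By Lemma~\ref{lemdeg}~\ref{degiii} and the Morse lemma, there are $q_i\in\widetilde X$ with $f_i(q_i)$ bounded. Each point of $\Lambda_{\rho_i}$ is the endpoint of the image of a ray starting at $q_i$, and these images are uniform quasi-geodesics.

If the $d_i$-distance from $q_i$ to the pieces is unbounded, then along a subsequence all these quasi-geodesics begin with one of two geodesic segments of diverging length. In that case $\Lambda_\infty$ has two points.

Otherwise, we may take $q_i$ to be a vertex. After composing $f_i$ with a deck transformation and conjugating $\phi_i$ accordingly, it is a fixed vertex of a piece $Z$, for which we can use $\alpha_i=1$. Any sequence of rays from this vertex has a subsequence that either converges to a ray in $Z$ or leaves $Z$ through a fixed half edge $h$. The endpoints of the images then converge to a point of $\Lambda_\sigma$ or to $z_h$. So $\Lambda_\infty$ lies in the union of $\Lambda_\sigma$ and a countable set.
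\end{proof}

\section{A flow that lengthens all closed geodesics}\label{secflow}
We now use the hypothesis $\delta<1$. Volumes in the unit tangent bundle of $\HH$ refer to the Liouville measure.

\begin{definition}
A unit tangent vector $\nu=(o,v)$ is an \emph{$\varepsilon$-cut} for $\rho\in R$ if, seen from $o$, all $a\in\Lambda_\rho$ satisfy $|v\cdot a|\ge\varepsilon$, and both signs of $v\cdot a$ occur.
\end{definition}

\begin{lemma}\label{lemcuts}
For $\mu_0>0$ and $t_0<1$, there are $\varepsilon,\kappa>0$ with the following property. Let $\rho\in R$ satisfy $\mu(\rho)\ge\mu_0$ and $\delta(\rho)\le t_0$, and let $p$ lie on the geodesic between two points $x,y\in\Lambda_\rho$. Then the $\varepsilon$-cuts $\nu=(o,v)$ with $d(o,p)\le1$, $x\in D_\nu$ and $y\notin D_\nu$ have volume at least $\kappa$.
\end{lemma}

\begin{proof}
After conjugating $\rho$, we may take the triple $(x,y,p)$ to be a fixed one. Let $Q$ be the set of all $\nu=(o,v)$ with $d(o,p)\le1$, $x\in D_\nu$ and $y\notin D_\nu$, and let $2\kappa$ be its volume. If no $\varepsilon$ works, there is a sequence $\rho_i$ satisfying~\ref{hypa} whose $1/i$-cuts in $Q$ have volume less than $\kappa$. We may assume that the limit sets converge to a compact set $\Lambda_\infty$.

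By Proposition~\ref{proplimit}, $\Lambda_\infty$ can be covered by balls whose radii have arbitrarily small sum. For fixed $o$, the directions $v$ for which $\partial D_\nu$ meets a ball of radius $r$ have measure $O(r)$. Hence $\partial D_\nu\cap\Lambda_\infty=\emptyset$ for almost all $\nu\in Q$. Each such $\nu$ is a $1/i$-cut for $\rho_i$ for all large $i$. Fatou's lemma now gives $2\kappa\le\kappa$, a contradiction.
\end{proof}

\begin{proposition}\label{propcocycle}
For $\mu_0>0$ and $t_0<1$, there is a constant $C$ such that every $\rho\in R$ with $\mu(\rho)\ge\mu_0$ and $\delta(\rho)\le t_0$ has a tangent vector $u$ with
\[ 2\ell_\gamma(\rho)\le d\ell_\gamma(u)\le C\ell_\gamma(\rho)\qquad\text{for all }\gamma\in F\setminus\{1\}\ . \]
\end{proposition}

\begin{proof}
Take $\varepsilon$ and $\kappa$ from Lemma~\ref{lemcuts}, and let $\cN$ be the set of $\varepsilon$-cuts for $\rho$. It is closed and $\Gamma$-invariant. It is also cocompact, because by Lemma~\ref{lemvar}~\ref{varii} its base points have bounded distance from the convex hull of $\Lambda_\rho$. Let $\chi_\nu$ be the indicator function of the half space $\langle v,\cdot\rangle>0$. For $z,z'\in\HH$, put
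\[ \Xi(z,z')=\frac12\int_{\cN}\bigl(\chi_\nu(z')-\chi_\nu(z)\bigr)A_\nu\,d\nu\ \in\ \mathfrak{g}\ . \]
For $\nu$ in a compact subset of $\cN$, the closures of the $\Pi_\nu$ lie in a compact subset of $\HH\cup(S^n\setminus\Lambda_\rho)$. Only finitely many translates of that subset meet the segment $[z,z']$, so the integrand has compact support.

The function $\Xi$ is equivariant and satisfies $\Xi(z,z')+\Xi(z',z'')=\Xi(z,z'')$. Therefore $u(\gamma)=\Xi(z,\rho(\gamma)z)$ is a cocycle on $\Gamma$. A change of $z$ alters it by a coboundary, which does not affect $d\ell_\gamma(u)$.

Given $\gamma\in F\setminus\{1\}$, we may thus put $z$ on the axis of $\rho(\gamma)$. Let $x$ and $y$ be the attracting and the repelling fixed point, and let $\cN_\gamma\subset\cN$ consist of the cuts with $x\in D_\nu$ and $y\notin D_\nu$. Only the cuts in $\pm\cN_\gamma$ whose hyperplane crosses $[z,\rho(\gamma)z]$ contribute, and $\nu$ and $-\nu$ contribute equally. By Lemma~\ref{lemvar},
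\[ d\ell_\gamma(u)=\int_{\cN_\gamma/\langle\gamma\rangle}\frac{\langle A_\nu x,y\rangle}{\langle x,y\rangle}\,d\nu\ , \]
with an integrand between $\varepsilon$ and $1/\varepsilon$.

The base points of $\cN_\gamma$ lie in the tube of radius $\arcosh(1/\varepsilon)$ about the axis. So the volume of $\cN_\gamma/\langle\gamma\rangle$ is at most $C'\ell_\gamma$, where $C'$ depends only on $\varepsilon$ and $n$. Integrating Lemma~\ref{lemcuts} over one period of the axis shows that this volume is at least $\kappa\ell_\gamma/2$, since a unit ball meets the axis in length at most $2$. It remains to multiply $u$ by $4/(\varepsilon\kappa)$.
\end{proof}

\begin{proposition}\label{propflow}
For $0<t\le1$ and $L>0$, the inclusion of $W=\{\rho\in R^{<t}:\sys(\rho)>L\}$ into $R^{<t}$ is a weak equivalence.
\end{proposition}

\begin{proof}
Fix three pairwise non-commuting elements of $F$. Sending $\rho$ to the center of the ideal triangle spanned by their attracting fixed points defines a smooth $G$-equivariant map $R\to\HH$. Let $R_0$ be one of its fibers. Conjugation by translations gives a diffeomorphism $R\cong\HH\times R_0$ under which all lengths depend only on the second factor. We may therefore work in $R_0$, where the sets~\eqref{eqncompact} are compact. Every compact subset of $R_0\cap R^{<t}$ lies in one of the open sets
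\[ B=\{\rho\in R_0:\mu(\rho)>\mu_0,\ \delta(\rho)<t_0\}\ ,\qquad\mu_0>0,\quad t_0<t\ . \]
So it suffices to show that $B\cap W\to B$ is a homotopy equivalence.

Project the tangent vector of Proposition~\ref{propcocycle} to $R_0$, and extend it to a smooth vector field $V$ near its base point. By Lemma~\ref{lemvar}~\ref{variii}, on a small neighborhood we have $\ell_\gamma\le d\ell_\gamma(V)\le2C\ell_\gamma$ for all $\gamma$. These conditions are convex, so a partition of unity gives a smooth vector field on all of $B$ that satisfies them.

Along a trajectory, each length is multiplied in time $s$ by a factor between $e^s$ and $e^{2Cs}$. For bounded $s\ge0$, the trajectory thus stays in a set of the form~\eqref{eqncompact}, whose intersection with $R_0$ is a compact subset of $B$ by~\ref{R1}. Hence the flow exists for all positive times. It preserves $B\cap W$, and it maps $B$ into $B\cap W$ as soon as $\mu_0e^s>L$.
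\end{proof}

\section{Disk systems and necks}\label{secdisks}
Let $\cT$ be the set of isomorphism classes of trees with valences at least three on which $\Gamma$ acts with finite stabilizers and finitely many orbits of edges. Inversions of edges are allowed. The subgroup $F$ acts freely on such a tree $T$, and $T/F$ has between $g$ and $3g-3$ edges.

An oriented edge $e$ of $T$ points to a clopen set $P_e\subset\partial F$. The opposite edge $\bar e$ points to its complement. Different oriented edges give different sets, and the sets determine $T$. We write $T\ge T'$ if each set of $T'$ is a set of $T$. Equivalently, $T'$ arises from $T$ by collapsing edges. We regard $\cT$ as a category with one morphism $T\to T'$ whenever $T\ge T'$.

\begin{definition}\label{defdisks}
A \emph{disk system} of type $T\in\cT$ for a representation $\rho$ assigns to each oriented edge $e$ a unit tangent vector $\nu_e=(o_e,v_e)$ such that
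\begin{itemize}[itemsep=0pt]
\item $\nu_{\gamma e}=\rho(\gamma)\nu_e$ and $\nu_{\bar e}=-\nu_e$,
\item the disks $D_e:=D_{\nu_e}$ of the edges issuing from any one vertex are pairwise disjoint.
\end{itemize}
We write $A_e=A_{\nu_e}$ and $\Pi_e=\Pi_{\nu_e}$. The space of pairs $(\rho,\nu)$ with $\rho\in R$ is denoted by $E_T$, and its image in $R$ by $C_T$. For $O\subset R$, the preimage of $O$ in $E_T$ is denoted by $E_T|O$.
\end{definition}

Along an edge path without backtracking, the disks are strictly nested, and the distances between consecutive hyperplanes have a positive lower bound. This is the usual ping-pong argument. It shows that a faithful representation with a disk system is convex cocompact, and that $\xi_\rho(P_e)$ lies in the interior of $D_e$. It also shows that forgetting edges defines maps $E_T\to E_{T'}$ for $T\ge T'$. In particular, $C_T\subset C_{T'}$.

\begin{lemma}\label{lemconvex}
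The set $C_T$ is open, and $E_T|O\to O$ is a homotopy equivalence for every open $O\subset C_T$. A representation $\rho\in R$ lies in $C_T$ as soon as $\rho|_F$ has a disk system of type $T$.
\end{lemma}

\begin{proof}
Two disks $D_\nu$ and $D_{\nu'}$ are disjoint if and only if $\langle v+v',x\rangle<0$ for all future null vectors $x$. This condition is clearly sufficient. Conversely, disjoint disks are antipodal caps of equal radius when seen from the midpoint $p$ of the common perpendicular of their hyperplanes, and then $v+v'$ is a positive multiple of $p$.

Now let $\nu^1,\dots,\nu^k$ be disk systems of type $T$ for $\rho|_F$, and let $\lambda_j\ge0$ have sum one. The vectors $v_e=\sum_j\lambda_jv_e^j$ again satisfy the above linear inequalities. They are spacelike, because $\langle v_e,\cdot\rangle$ is positive on $\xi_\rho(P_e)$ and negative on $\xi_\rho(P_{\bar e})$. So they define disks that are disjoint at each vertex. Normalize $v_e$, and let $o_e$ be the normalized orthogonal projection of $\sum_j\lambda_jo_e^j$ to $v_e^\perp$. This defines convex combinations of disk systems, continuously and $G$-equivariantly.

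Averaging the systems $e\mapsto\rho(\gamma)^{-1}\nu_{\gamma e}$ over $\gamma\in\Gamma/F$ turns a disk system for $\rho|_F$ into one for $\rho$. This proves the last statement.

If we perturb $\rho$ and keep $\nu_e$ fixed on representatives of the $F$-orbits of edges, we still have a disk system for $\rho|_F$, since only finitely many open conditions are involved. After averaging, we see that $C_T$ is open and that $E_T\to C_T$ has local sections. A partition of unity gives a section over $O$, and convex combinations deform $E_T|O$ onto it.
\end{proof}

We say that $(\rho,\nu)\in E_T$ is \emph{$w$-wide} along $T'\le T$ if the following holds for each oriented edge $e$ of $T$ that belongs to $T'$: The enlarged disk $\exp(-\frac w2A_e)D_e$ is disjoint from the disks of the other edges of $T$ that issue from the same vertex as $e$.

In this case, the hyperplanes of those other edges have distance at least $w/2$ from $\Pi_e$. The axis of $\rho(\gamma)$ crosses in order the hyperplanes along the axis of $\gamma$ in $T$. Hence $\ell_\gamma(\rho)$ is at least $w/2$ times the translation length of $\gamma$ on $T'$. The graph $T'/F$ has at most $(6g)^k$ closed paths of length $k$, so~\ref{R1} gives
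\begin{equation}\label{eqnwide}
\sys(\rho)\ge\frac w2\ ,\qquad\delta(\rho)\le\frac{2\log(6g)}{w}\ .
\end{equation}

\begin{lemma}[Stretching]\label{lemstretch}
For each $T'\in\cT$, there are maps $S_w^{T'}:E_T\to E_T$, defined for all $T\ge T'$ and depending continuously on $w\ge0$, with the following properties:
\begin{pnum}
\item\label{stri} They commute with the forgetful maps between trees $\ge T'$, and $S_0^{T'}$ is the identity.
\item\label{strii} The image of $S^{T'}_w$ is $w$-wide along $T'$. Moreover, $S_w^{T'}$ preserves the property of being $w'$-wide along $T''$, for all $w'$ and all $T''\le T$.
\item\label{striii} Each length $\ell_\gamma$ is non-decreasing in $w$. In particular, $S_w^{T'}$ preserves $E_T|R^{<t}$.
\end{pnum}
\end{lemma}

\begin{proof}
Choose once and for all a vertex $b$ of $T'$, and let $(\rho,\nu)\in E_T$. For vertices $p,q$ of $T'$ joined by the edge path $e_1,\dots,e_k$, put $m(p,q)=\exp(wA_{e_1})\cdots\exp(wA_{e_k})$. Then $m(p,q)m(q,r)=m(p,r)$ and $m(\gamma p,\gamma q)=\rho(\gamma)m(p,q)\rho(\gamma)^{-1}$. Consequently,
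\[ \rho^w(\gamma)=m(b,\gamma b)\rho(\gamma) \]
is a representation, and $\rho^w(\gamma)m(b,p)=m(b,\gamma p)\rho(\gamma)$. For an oriented edge $e$ of $T$ whose origin lies over the vertex $p$ of $T'$, define
\[ \nu_e^w=\begin{cases}m(b,p)\exp(\frac w2A_e)\,\nu_e&\text{if $e$ belongs to $T'$,}\\ m(b,p)\,\nu_e&\text{otherwise.}\end{cases} \]
This assignment is $\rho^w$-equivariant and satisfies $\nu^w_{\bar e}=-\nu^w_e$.

Up to the common isometry $m(b,p)$, the only change at a vertex of $T$ is that the vectors of the edges of $T'$ have moved forward by $w/2$ along their own geodesics. By~\eqref{eqndisk}, this shrinks their disks and their enlarged disks. So $\nu^w$ is a disk system, and~\ref{strii} holds. The kernel of $\rho^w$ is finite by ping-pong, and therefore acts trivially on $T'$. Since $\rho^w$ agrees with $\rho$ on the stabilizer of $b$, it is faithful. We set $S^{T'}_w(\rho,\nu)=(\rho^w,\nu^w)$, and~\ref{stri} is clear from the formulas.

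The derivative of $\rho^w$ is the cocycle $u(\gamma)=\sum_{e\in[b,\gamma b]}A_{\nu^w_e}$. Replacing $b$ in this sum by a vertex on the axis of $\gamma$ in $T'$ changes $u$ by a coboundary. Each disk that then occurs has the attracting fixed point of $\rho^w(\gamma)$ in its interior and the repelling one in its exterior. Lemma~\ref{lemvar} gives $d\ell_\gamma(u)>0$, which proves~\ref{striii}.
\end{proof}

A given group may have many disk systems that cross each other. The following notion singles out compatible ones.

\begin{definition}
A non-empty proper clopen subset $P\subset\partial F$ is a \emph{neck} of $\rho\in R$ if there is a unit tangent vector $\nu=(o,v)$ such that, seen from $o$, we have $|a-v|<1/10$ on $\xi_\rho(P)$ and $|a+v|<1/10$ on $\xi_\rho(\partial F\setminus P)$. We call $\nu$ a \emph{center} of the neck.
\end{definition}

Being a neck is an open condition on $\rho$. If $(\rho,\nu)$ is $7$-wide along $T'$, then all sets $P_e$ of $T'$ are necks. This follows from~\eqref{eqndisk}, because $2-2\tanh(7/2)<1/100$.

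\begin{lemma}\label{lemnecks}
\begin{pnum}
\item\label{necki} If all sets $P_e$ of $T\in\cT$ are necks of $\rho$, then $\rho\in C_T$.
\item\label{neckii} There is $L>0$ such that, for every $\rho\in R$ with $\sys(\rho)>L$, the necks of $\rho$ are exactly the sets $P_e$ of a tree $T(\rho)\in\cT$.
\end{pnum}
\end{lemma}

\begin{proof}
\ref{necki} Choose centers $\nu_e$ equivariantly for $F$, with $\nu_{\bar e}=-\nu_e$. By Lemma~\ref{lemconvex}, it suffices to show that they form a disk system for $\rho|_F$. Let $e,e',e''$ be distinct edges issuing from one vertex, and suppose $z\in D_e\cap D_{e'}$. Pick $a\in\xi_\rho(P_e)$, $b\in\xi_\rho(P_{e'})$ and $c\in\xi_\rho(P_{e''})$. Seen from $o_e$,
\[ \frac{|z-a|\,|b-c|}{|z-b|\,|a-c|}\le\frac{2\cdot\frac15}{(\sqrt2-\frac1{10})\cdot\frac95}<1\ . \]
By symmetry, the reciprocal of this cross ratio is less than one when seen from $o_{e'}$. This is absurd.

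\ref{neckii} Any two necks $P$ and $Q$ are \emph{nested}, meaning that one of the sets $P\cap Q$, $P\setminus Q$, $Q\setminus P$ and $\partial F\setminus(P\cup Q)$ is empty. Otherwise, take points $a,b,c,d$ in their images, in this order. The cross ratio $|a-b|\,|c-d|\,/\,(|a-c|\,|b-d|)$ would be less than one when seen from a center of $P$, and greater than one when seen from a center of $Q$.

Next we show that, if $\sys(\rho)$ is large enough, some free cocompact $F$-tree $T$ with valences at least three consists of necks. If not, apply Lemma~\ref{lemdeg} to a sequence of counterexamples satisfying~\ref{hypb}. The pieces are finite trees, and collapsing them gives a free cocompact tree whose edges are the long edges. Let $(o,v)$ be tangent to the image of a long edge at its midpoint. The rays from this midpoint map to uniform quasi-geodesics that begin with a geodesic segment of diverging length in the direction $\pm v$. Seen from $o$, their endpoints converge uniformly to $\pm v$. So all long edges give necks for large $i$, a contradiction.

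Finally, let $P$ be a neck that is not one of the sets $P_e$ of $T$. By nestedness, exactly one of the two sides of each edge meets both $P$ and its complement. Orient the edge towards that side. At most one edge then points away from each vertex, and there is no infinite directed path because $P$ is clopen. Hence all edges point towards one vertex, and $P$ is a union of sets $P_e$ of edges issuing from it.

The necks assigned in this way to a given vertex are nested partitions of the finite set of its edges. They define a finite tree, by which we replace the vertex. The resulting tree $T(\rho)$ has valences at least three, carries a free cocompact action of $F$, and has exactly the necks as its oriented edges. The set of necks is $\Gamma$-invariant, so the action extends to $\Gamma$, and $T(\rho)\in\cT$.
\end{proof}

\section{The local-to-global theorem}\label{secglobal}
The following is the main technical result:

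\begin{theorem}\label{thmglobal}
Let $\Gamma$ be finitely generated, virtually free and not virtually cyclic. For $n\ge1$ and $0<t\le1$, the inclusions induce weak equivalences
\[ \hocolim_{T\in\cT}C_T\ \longleftarrow\ \hocolim_{T\in\cT}\,(C_T\cap R^{<t})\ \longrightarrow\ R^{<t}\ . \]
In addition, each inclusion $C_T\cap R^{<t}\to C_T$ is a homotopy equivalence.
\end{theorem}

\begin{proof}
Take $L$ from Lemma~\ref{lemnecks} and $W$ as in Proposition~\ref{propflow}. Let $U_T\subset W$ be the open set of those $\rho$ for which all sets $P_e$ of $T$ are necks. Fix $w\ge7$ with $w/2>L$ and $2\log(6g)/w<t$. By~\eqref{eqnwide}, a disk system that is $w$-wide along $T$ has its representation in $U_T$.

The maps $S^T_s$ for $0\le s\le w$ preserve $E_T|R^{<t}$ and deform $E_T$ into it. With Lemma~\ref{lemconvex}, this proves the last statement, and hence the statement about the left map. For the right map, Lemma~\ref{lemconvex} lets us work with the map $\mathrm{pr}$ in the sequence
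\[ \mathbb{E}':=\hocolim_{T}E_T|U_T\ \xrightarrow{\ \ j\ \ }\ \mathbb{E}:=\hocolim_{T}E_T|R^{<t}\ \xrightarrow{\ \mathrm{pr}\ }\ R^{<t}\ . \]

\emph{The composite $\mathrm{pr}\circ j$ is a weak equivalence.} It factors as $\mathbb{E}'\to\hocolim_TU_T\to W\to R^{<t}$. The first map is a weak equivalence by Lemma~\ref{lemconvex}, since $U_T\subset C_T$ by Lemma~\ref{lemnecks}~\ref{necki}. For $\rho\in W$, the poset of all $T$ with $\rho\in U_T$ has the greatest element $T(\rho)$ and is therefore contractible. The second map is then a weak equivalence by the Seifert--van Kampen theorem in the form~\cite[Theorem~A.3.1]{lurie}. The third map is one by Proposition~\ref{propflow}.

\emph{The map $j$ has a right homotopy inverse.} The space $\mathbb{E}$ is glued from the products $(E_{T_0}|R^{<t})\times\Delta^k$ for the chains $T_0>\dots>T_k$. Writing $(s_0,\dots,s_k)$ for the barycentric coordinates, the face $s_0=0$ is attached by the forgetful map to $E_{T_1}$. Such a chain has at most $2g-2$ members. Put $\eta=1/(4g)$. We first apply the homotopy
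\[ (x,s)\longmapsto\bigl(S^{T_0}_{\lambda s_0}\circ\dots\circ S^{T_k}_{\lambda s_k}(x),\,s\bigr)\ ,\qquad0\le\lambda\le w/\eta\ . \]
By Lemma~\ref{lemstretch}~\ref{stri} and~\ref{striii}, it respects the gluing and stays in $\mathbb{E}$. We then keep the resulting disk system $x'$ fixed, and move $s$ linearly to the point $s'$ whose coordinates are proportional to $\max(s_i-\eta,0)$. This is possible because some $s_i$ exceeds $\eta$. It respects the gluing because coordinates that vanish remain zero.

The simplex is covered by the closed sets $\{s_0,\dots,s_{i-1}\le\eta\le s_i\}$. On the $i$-th of them, $s'$ lies in the face belonging to $T_i>\dots>T_k$, and $x'$ is $w$-wide along $T_i$ by Lemma~\ref{lemstretch}~\ref{strii}. So there the end of the homotopy is given by a continuous map to $(E_{T_i}|U_{T_i})\times\Delta^{k-i}$. These maps assemble to a map $r:\mathbb{E}\to\mathbb{E}'$ with $j\circ r\simeq\mathrm{id}$.

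Thus $j$ has both a left and a right inverse in the homotopy category. So $j$ is a weak equivalence, and then so is $\mathrm{pr}$.
\end{proof}

\part{Applications to operads and conformal geometry}

\section{The modular envelope of the framed little disks operad}\label{secoperad}
From now on, $\Gamma=F=F_g$, and $G$ is the group of orientation-preserving isometries.

We use Budney's conformal model~\cite{budney} for the cyclic operad $\fE_n$. Fix a unit tangent vector $\nu_0$ with disk $D_0$, and an involution $\tau\in G$ with $\tau\nu_0=-\nu_0$. Let $K\simeq\mathrm{SO}(n)$ be the stabilizer of $D_0$ in $G$. An element $\alpha\in G$ is regarded as the disk $\alpha D_0$ with a framing. For a finite set $I$ with at least two elements, set
\[ \fE_n(I)=G\backslash\{(\alpha_i)\in G^I:\text{the disks $\alpha_iD_0$ are pairwise disjoint}\}\ , \]
where for $|I|=2$ we also allow complementary disks. To compose along $i\in I$ and $i'\in I'$, choose representatives with $\alpha'_{i'}=\alpha_i\tau$, and take the union of the remaining framed disks. Excluding tangent disks, as we do, does not change the homotopy type.

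Note that $\fE_n(\{1,2\})$ is a principal $K$-bundle over the contractible space of disks that are equal to $D_0$ or lie in its interior. So the inclusion of the subspace $K$ of complementary pairs is a homotopy equivalence.

\begin{definition}[Derived modular envelope~\cite{costello,giansiracusa}]
Let $\mathsf{Gr}_g$ be the category of finite connected graphs of rank $g$ without legs and with valences at least two. Its morphisms are the contractions of subforests followed by isomorphisms. With $I_p$ the set of half edges at a vertex $p$, we set
\[ \Env_g(\fE_n)=\hocolim_{X\in\mathsf{Gr}_g}\ \prod_{p\in X}\fE_n(I_p)\ . \]
\end{definition}

Allowing univalent vertices gives the same homotopy type, because contracting the hanging trees is left adjoint to the inclusion of $\mathsf{Gr}_g$.

\begin{definition}[The moduli space]
Let $\cG$ be the topological groupoid with object space $R$ whose morphisms $\rho\to\rho'$ are the orientation-preserving isometries $\HH/\rho(F)\to\HH/\rho'(F)$. For a space $Y\to R$ with an action of $\cG$, let $Y\hq\cG$ be the classifying space of the action groupoid. We set $\cS_g^n(t)=R^{<t}\hq\cG$.
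\end{definition}

A morphism of $\cG$ is a pair $(\alpha,\phi)\in G\times\Aut(F)$ with $\rho'\phi=\alpha\rho\alpha^{-1}$, taken modulo the pairs $(\rho(\gamma),c_\gamma)$, where $c_\gamma$ is conjugation by $\gamma\in F$. After choosing representatives for $\Out(F)$, the space of $k$-simplices in the nerve of the action groupoid is $Y\times(G\times\Out(F))^k$. Hence $-\hq\cG$ preserves weak equivalences. Moreover, there is a fiber sequence
\begin{equation}\label{eqnfiber}
Y\hq G\longrightarrow Y\hq\cG\longrightarrow B\Out(F)\ .
\end{equation}

\begin{theorem}\label{thmmain}
For $n\ge1$, $g\ge2$ and $0<t\le1$, there is a canonical zigzag of weak equivalences
\[ \cS_g^n(t)\ \simeq\ \Env_g(\fE_n)\ . \]
\end{theorem}

\begin{proof}
Let $\cT^+$ be the category of free cocompact $F$-trees with valences at least two and equivariant collapse maps. An object is a pair $(T,k)$ of a tree $T\in\cT$ and, for each orbit of edges, the number $k_e\ge1$ of parts into which it is subdivided. The functor $\cT^+\to\cT$ is an opfibration: the cocartesian lift of $T\ge T'$ collapses all parts of the edges outside $T'$. The fiber over $T$ is a product of copies of $\Delta_{\mathrm{inj}}^{\mathrm{op}}$, one for each edge of $T/F$. The group $\Out(F)$ acts on $\cT^+$, and the Grothendieck construction of this action is equivalent to $\mathsf{Gr}_g$.

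Let $\widehat E_{(T,k)}$ be the space of pairs $(\rho,(\alpha_e))$ of a representation and a framed disk for each oriented edge of the subdivided tree. We require that $\alpha_{\gamma e}=\rho(\gamma)\alpha_e$ and $\alpha_{\bar e}=\alpha_e\tau$, and that the edges issuing from each vertex represent an operation of $\fE_n$. Any choice of operations at the vertices of the quotient graph, together with one $\alpha_e$, determines all other $\alpha_e$ and then $\rho$. Therefore
\begin{equation}\label{eqndevelop}
\widehat E_{(T,k)}\cong G\times\prod_p\fE_n(I_p)\ ,
\end{equation}
where $p$ runs through the vertices of the quotient graph. Modulo $G$, forgetting edges corresponds to operadic composition. By ping-pong, $\rho\in C_T$.

We claim that the induced map
\begin{equation}\label{eqnframed}
\widehat{\mathbb{E}}:=\hocolim_{\cT^+}\widehat E\longrightarrow\hocolim_{T\in\cT}C_T
\end{equation}
is a weak equivalence. As $\cT^+\to\cT$ is an opfibration, it suffices to show this for $\hocolim_k\widehat E_{(T,k)}\to C_T$ with $T$ fixed.

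Consider the subdiagram in which all parts of each edge of $T$ carry the same disk. In~\eqref{eqndevelop}, this replaces the factor of each bivalent vertex by $K$, so its inclusion is an objectwise equivalence. Let $\overline E_T$ be the space of disk systems with the base points $o_e$ forgotten. Each edge of $T/F$ gives a principal $K$-bundle of framings over $\overline E_T$, and our subdiagram is the fiber product of the \v{C}ech nerves of these bundles. Its homotopy colimit is thus weakly equivalent to $\overline E_T$. Finally, $\overline E_T\to C_T$ is a homotopy equivalence by the proof of Lemma~\ref{lemconvex}. This proves the claim.

The map~\eqref{eqnframed} and the two maps of Theorem~\ref{thmglobal} are maps over $R$, and they are equivariant for $G\times\Aut(F)$. The element $(\rho(\gamma),c_\gamma)$ fixes every point over $\rho$, because the trees and the disks are $F$-equivariant. So all three are maps of $\cG$-spaces, and we obtain $\cS_g^n(t)\simeq\widehat{\mathbb{E}}\hq\cG$.

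The space $\widehat{\mathbb{E}}$ is a principal $G$-bundle over $\hocolim_{\cT^+}\prod_p\fE_n(I_p)$. The functor from its action groupoid for $\cG$ to the action groupoid of $\Out(F)$ on this base is fully faithful and has local sections on objects. It therefore induces a weak equivalence
\[ \widehat{\mathbb{E}}\hq\cG\ \simeq\ \Bigl(\hocolim_{\cT^+}\prod_p\fE_n(I_p)\Bigr)\hq\Out(F)\ \simeq\ \Env_g(\fE_n)\ . \qedhere \]
\end{proof}

\begin{remark}
For $n=1$, every convex cocompact free group has $\delta<1$, and $\fE_1$ is the associative operad. The theorem then recovers the ribbon graph model for the moduli space of hyperbolic surfaces with geodesic boundary.
\end{remark}

For $n=2$, the points of $R$ are precisely the Schottky representations, classical or not.

\begin{corollary}\label{corschottky}
Let $n=2$, $g\ge2$ and $0<t\le1$. The inclusion of the Schottky representations with $\delta<t$ into the space of all Schottky representations of $F_g$ is a homotopy equivalence.
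\end{corollary}

\begin{proof}
By the quasiconformal deformation theory of Schottky groups, $R\hq\cG$ is the homotopy quotient of the Teichmüller space of genus $g$ by the handlebody group. So it is a classifying space for that group. The composite $\Env_g(\fE_2)\simeq\cS_g^2(t)\to R\hq\cG$ classifies the bundle of handlebodies obtained by gluing balls along the framed disks. For $g\ge2$, this map is a weak equivalence by the main theorem of~\cite{giansiracusa}. By~\eqref{eqnfiber}, the map $R^{<t}\hq G\to R\hq G$ is then a weak equivalence, and hence so is the inclusion of manifolds $R^{<t}\to R$.
\end{proof}

\section{Homotopy groups in low degrees}\label{seclow}
Recall that a map is \emph{$m$-connected} if it is bijective on $\pi_i$ for $i<m$ and surjective on $\pi_m$.

\begin{corollary}\label{corconn}
For $n\ge2$ and $0<t\le1$, the inclusion $R^{<t}\to\Hom(F,G)=G^g$ is $(n-1)$-connected. For $n\ge3$, there is an exact sequence
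\[ 1\longrightarrow(\mathbb{Z}/2)^g\longrightarrow\pi_1\,\cS_g^n(t)\longrightarrow\Out(F)\longrightarrow1\ , \]
and for $n\ge4$ we have $\pi_2\,\cS_g^n(t)\cong\mathbb{Z}/2$.
\end{corollary}

\begin{proof}
Dropping the disjointness condition in the definition of $\overline E_T$ gives the product $Y_T$ of $G^g$ with one copy of the space of round disks for each edge of $T/F$. The space of round disks is homotopy equivalent to $S^n$, so $Y_T\to G^g$ is $n$-connected.

After adding framings, the inclusion $\overline E_T\subset Y_T$ becomes, as in~\eqref{eqndevelop}, the product of $G$ with the inclusions $\fE_n(I_p)\subset G\backslash G^{I_p}$. Right multiplication by $\exp(sA_{\nu_0})$ shrinks each framed disk to a point, its center. So $\fE_n(I_p)$ is weakly equivalent to the space of tuples with distinct centers. That space is the complement of finitely many closed submanifolds of codimension $n$, and its inclusion is $(n-1)$-connected.

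It follows that each map $C_T\to G^g$ is $(n-1)$-connected. The poset $\cT$ is the spine of Outer space and is contractible~\cite{cv}. Therefore $\hocolim_TC_T\to G^g$ is $(n-1)$-connected, and Theorem~\ref{thmglobal} gives the first statement.

The remaining ones follow from~\eqref{eqnfiber} and the fiber sequence $G\to R^{<t}\to R^{<t}\hq G$. Here we use that $\pi_1G=\mathbb{Z}/2$ and $\pi_2G=0$, and that the orbit maps $G\to G^g$ are null-homotopic, being homotopic to the orbit map of the trivial representation.
\end{proof}

In the next degree, the two spaces are very different:

\begin{proposition}\label{propinfinite}
For even $n\ge4$ and $0<t\le1$, the groups $\pi_{n-1}R^{<t}$ and $\pi_{n-1}\,\cS_g^n(t)$ have infinite rank.
\end{proposition}

\begin{proof}
For $\gamma\in F\setminus\{1\}$, the derivative of $\rho(\gamma)$ at its attracting fixed point is an automorphism of an oriented vector bundle of rank $n$ over $R$. Its mapping torus is a bundle over $R\times S^1$. Integrating the Euler class of this bundle over $S^1$ gives a class $\epsilon_\gamma\in H^{n-1}(R;\mathbb{Z})$.

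Let $T$ be the Cayley tree of a basis $\mathcal{B}$ of $F$, let $s\in\mathcal{B}$, and let $\rho\in C_T$. Then there are disjoint disks $D_a$ for $a\in\mathcal{B}^{\pm1}$ such that $\rho(a)$ maps the exterior of $D_{a^{-1}}$ onto the interior of $D_a$. Let $\theta:S^{n-1}\to\mathrm{SO}(n)$ be the clutching function of $TS^n$, whose Euler number is $2$. We view $\mathrm{SO}(n)\subset G$ as the group of rotations of $D_s$. Replacing $\rho(s)$ by $\theta(q)\rho(s)$ gives a family $(\rho_q)_{q\in S^{n-1}}$ in $C_T$. By Theorem~\ref{thmglobal}, it is homotopic within $C_T$ to a family in $R^{<t}$.

For a cyclically reduced word $\gamma=a_1\cdots a_k$, the map $\rho_q(\gamma):D_{a_1}\to D_{a_1}$ is the composite of the embeddings $\rho_q(a_i):D_{a_{i+1}}\to D_{a_i}$, with indices modulo $k$. A family of orientation-preserving embeddings of disks has, through its derivative, a class in $\pi_{n-1}\mathrm{SO}(n)$, and these classes add under composition. A letter $s$ contributes $\theta$. A letter $s^{-1}$ contributes $\theta^{-1}$ acting on the disk complementary to $D_s$, which is the mirror image of $D_s$. Both contributions have Euler number $2$. So, up to a sign independent of $\gamma$, the value of $\epsilon_\gamma$ on our family is twice the number of letters $s^{\pm1}$ in $\gamma$.

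Now fix a basis $s_1,\dots,s_g$, and take $\mathcal{B}=\{s_1s_2^k,s_2,\dots,s_g\}$, $s=s_2$ and $\gamma=s_1s_2^j$ for $j,k\in\mathbb{Z}$. The value is $\pm2|j-k|$, and the matrix $(|j-k|)$ has infinite rank. This proves the claim for $R^{<t}$. The kernel of $\pi_{n-1}R^{<t}\to\pi_{n-1}\,\cS_g^n(t)$ is a quotient of the finitely generated group $\pi_{n-1}G$, which gives the claim for $\cS_g^n(t)$.
\end{proof}

\section{A moduli space of conformally flat four-manifolds}\label{secpsc}
Let $\Met(M)$ again be the space of locally conformally flat metrics of positive scalar curvature on $M$, with the smooth topology. We need two known results about a closed conformally flat manifold of dimension $n\ge4$:
\begin{itemize}
\item If its scalar curvature is positive, then its developing map is injective and identifies it with the quotient of the domain of discontinuity by the holonomy group~\cite{sy}. This group is convex cocompact~\cite{izeki}.
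\item If it is the quotient of the domain of discontinuity of a non-elementary convex cocompact group, then its conformal class contains a metric of positive scalar curvature if and only if $\delta<(n-2)/2$, see~\cite{nayatani}.
\end{itemize}

\begin{theorem}\label{thmpsc}
Let $M$ be the connected sum of $g\ge2$ copies of $S^1\times S^3$. Then the homotopy quotient $\Met(M)\hq\Diff^+(M)$ is weakly equivalent to $\Env_g(\fE_4)$. It is connected, its fundamental group is an extension of $\Out(F_g)$ by $(\mathbb{Z}/2)^g$, its second homotopy group is $\mathbb{Z}/2$, and its third homotopy group has infinite rank.
\end{theorem}

\begin{proof}
Let $\mathrm{Conf}(M)$ be the space of conformal classes of the metrics in $\Met(M)$. For a metric $h$ and a positive function $f$, the metric $f^2h$ has positive scalar curvature exactly if $-6\Delta_hf+\mathrm{scal}_h\,f>0$. This condition is open, and it is convex in $f$. So the equivariant map $\Met(M)\to\mathrm{Conf}(M)$ is a weak equivalence.

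We compare the action groupoid of $\Diff^+(M)$ on $\mathrm{Conf}(M)$ with the restriction of $\cG$ to $R^{<1}$, for $n=4$. A family of classes in $\mathrm{Conf}(M)$ has, locally in the parameter, a continuous family of developing maps. By the results just quoted, its holonomies lie in $R^{<1}$, and the family is recovered from them as the family of quotients $(S^4\setminus\Lambda_\rho)/\rho(F)$.

Conversely, by the stability of convex cocompact groups these quotients form a smooth bundle of closed conformally flat manifolds over $R^{<1}$. Each fiber carries a conformal metric of positive scalar curvature. The base is connected by Corollary~\ref{corconn}, and the fiber over a classical Schottky group is $M$. Local trivializations of the bundle therefore give families in $\mathrm{Conf}(M)$.

By Liouville's theorem, the conformal diffeomorphisms between two such quotients are exactly the boundary values of the isometries between the corresponding hyperbolic manifolds. The two groupoids thus present the same topological stack, and $\mathrm{Conf}(M)\hq\Diff^+(M)\simeq\cS_g^4(1)$. The assertions now follow from Theorem~\ref{thmmain}, Corollary~\ref{corconn} and Proposition~\ref{propinfinite}.
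\end{proof}

\end{document}
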